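\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{fact}[subsection]{Fact}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathbb W}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{A converse to the purity theorem in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a family of principally polarized abelian varieties in characteristic zero, with $s$ moduli and Zariski dense monodromy. The purity theorems of de Jong--Oort and Yang bound the codimension of the Newton strata of its reductions, but do not say that these strata are nonempty. We show that in all large characteristics every Newton polygon of codimension less than $s$ occurs in the family, and every closed stratum of codimension $s$ is met. The base need not be proper. We also count the intersection points asymptotically. Among the consequences is the existence of supersingular smooth cubic threefolds, plane quintics and hyperelliptic curves of genus five in all large characteristics.
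\end{abstract}

\subjclass[2020]{Primary 14F30; Secondary 11G18, 14C17, 14K10}
\keywords{F-crystal, Newton polygon, purity, Hecke correspondence}
\maketitle

\section{Introduction}

By the purity theorem of de Jong and Oort \cite{dJO}, the Newton polygon of an $F$-crystal changes in codimension one if it changes at all. Vasiu \cite{Vasiu} proved that the strata are even affine over the base, and Yang \cite{Yang} proved purity for each break point separately. For a symmetric Newton polygon $\xi$ from $(0,0)$ to $(2g,g)$, put
$$c(\xi)=\sum_{i=1}^g\lceil\xi(i)\rceil .$$
In a family of principally polarized abelian varieties of dimension $g$ over an irreducible base, Yang's theorem bounds by $c(\xi)$ the codimension of each component of the locus where the polygon lies on or above $\xi$. In the moduli space this locus $W_\xi$ has codimension exactly $c(\xi)$ \cite{Oort}.

Purity does not tell us whether a given family meets $W_\xi$. This question has been treated one family at a time, mostly for curves, by degeneration or with the help of automorphisms. All $p$-ranks occur for curves \cite{FvdG}, supersingular curves of genus four exist for all $p$ \cite{KHS}, and many other polygons occur under congruence conditions on $p$ \cite{LMPT}; see the survey \cite{Pries}. Here we answer the question in large characteristic for every family with big monodromy, in the whole range allowed by dimensions. The \emph{number of moduli} of a family is the dimension of its image in the moduli space.

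\begin{thm}\label{main}
Let $R\subset\C$ be a finitely generated ring and $S$ an $R$-scheme of finite type with $S_\C$ smooth and connected. Let $A\to S$ be a principally polarized abelian scheme of relative dimension $g$. Assume that $A_\C$ has $s$ moduli and that its monodromy group is Zariski dense in $\Sp_{2g}$. Then there is a nonzero $r\in R$ such that, for every homomorphism from $R[1/r]$ to an algebraically closed field $k$ of positive characteristic:
\begin{enumerate}
\item[(a)] if $c(\xi)<s$, some fiber of $A$ over $S(k)$ has Newton polygon $\xi$;
\item[(b)] if $c(\xi)=s$, some fiber has Newton polygon on or above $\xi$.
\end{enumerate}
In particular there is a supersingular fiber whenever $s\geq\lfloor (g+1)^2/4\rfloor$.
\end{thm}

The theorem applies to every dense open subset of the base, so these fibers become Zariski dense as the characteristic grows. We deduce it from a count. Let $X$ be the moduli scheme of principally polarized abelian varieties of dimension $g$ with symplectic level $3$ structure, and $\overline X$ a smooth projective toroidal compactification. A point of $X(\C)$ is \emph{Hodge generic} if its Mumford--Tate group is $\mathrm{GSp}_{2g}$. An irreducible subvariety is Hodge generic if it contains such a point; these points are then dense in it.

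\begin{thm}\label{count}
Let $g\ge2$, and let $S\subset X_\C$ be a Hodge generic subvariety of dimension $c(\xi)\geq1$. Replace $S$ by any sufficiently small dense open subset, and choose a model over a finitely generated ring $R\subset\C$. For every $\epsilon>0$ there is a nonzero $r\in R$ such that, for all $R[1/r]\to k$ as above, the set $S_k\cap W_\xi$ is finite, the intersection number $[\overline S_k]\cdot[\overline W_\xi]$ on $\overline X_k$ is positive, and
$$\Bigl|\,\sum_{x\in S_k\cap W_\xi} i(x;S_k\cdot W_\xi)-[\overline S_k]\cdot[\overline W_\xi]\,\Bigr|\leq\epsilon\,[\overline S_k]\cdot[\overline W_\xi].$$
\end{thm}

\begin{cor}\label{examples}
The following hold over $\overline{\mathbb F}_p$ for all sufficiently large $p$.
\begin{enumerate}
\item[(i)] Every symmetric Newton polygon with $g=5$, including the supersingular one, occurs for $H^3(Y)(1)$ with $Y$ a smooth cubic threefold.
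\item[(ii)] There are supersingular smooth plane quintics and supersingular smooth hyperelliptic curves of genus five.
\item[(iii)] For fixed $g\geq2$, every $\xi$ with $c(\xi)<2g-1$ occurs for a smooth hyperelliptic curve, and every $\xi$ with $c(\xi)<3g-3$ occurs for a smooth curve.
\end{enumerate}
\end{cor}

Hyperelliptic curves of genus five show where the difficulty lies. They have $9$ moduli, and the supersingular locus has codimension $9$. But the closure of the family contains positive dimensional families of supersingular products, and these could absorb the whole intersection number. Theorem \ref{count} says that they absorb a proportion tending to zero. The proof uses no information on how the family degenerates.

None of the restrictions in Theorem \ref{main} can be dropped. A linear section of $X$ with algebraically independent coefficients misses $W_\xi$ at the generic points of $\operatorname{Spec}R/p$ when $c(\xi)>s$. A Hilbert modular surface has two moduli, yet at inert primes it has no fiber with $c(\xi)=1$. In characteristic $2$ there is no supersingular hyperelliptic curve of genus three \cite{SZ}, although $4<5$. Our proof gives no explicit bound for the excluded primes.

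The theorems are analogues for Newton strata of the results on likely intersections with special subvarieties over $\C$ \cite{ES,TT}. They also resemble Hrushovski's twisted Lang--Weil estimate \cite{Hr}. From that work we borrow the device of treating $T,T^p,T^{p^2},\ldots$ as independent variables when $p$ is large.

In Section 2 we show that, at a suitable scale, the periods of an $F$-crystal with polygon on or above $\xi$ nearly satisfy equations of degree independent of $p$ (Corollary \ref{tree}). In Section 3 we combine this with the Ax--Schanuel theorem to bound the tangency between $S_k$ and $W_\xi$ (Proposition \ref{loj}). Section 4 bounds the intersection number from below (Proposition \ref{positive}). In Section 5 we use Hecke correspondences to show that $W_\xi$ cannot concentrate along a fixed subvariety of dimension less than $c(\xi)$ (Proposition \ref{null}). Section 6 puts these together.

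\section{Results on $F$-crystals}

\subsection{Conventions}
For $g=1$, Theorem \ref{main} holds because the number of supersingular $j$-invariants is finite and tends to infinity with $p$. So let $g\geq2$. In Sections 2--5 we fix $\xi$ with $c=c(\xi)\geq1$, and put
$$m_i=\lceil\xi(i)\rceil,\qquad d=g(g+1)/2,\qquad n=d-c\geq1.$$
We write $\LG$ for the Lagrangian Grassmannian, which has dimension $d$. We write $X^*$ for the minimal compactification, and $H$ for a very ample power of the Hodge line bundle on it. Degrees in $X^*$ are taken with respect to $H$. The boundary of $\overline X$ is assumed to have simple normal crossings.

\subsection{}\label{ultra}
Our theorems assert that something holds for all $R[1/r]\to k$, for a suitable $r$. Suppose that such an assertion fails. Since $R$ is countable, it then fails for a sequence $R\to k_\nu$ in which each nonzero element of $R$ is eventually invertible, and we may take the $k_\nu$ countable. Fix a nonprincipal ultrafilter on the indices. The words ``almost all'', $\lim$, $o(\cdot)$ and $O(\cdot)$ refer to it.

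The ultraproduct of the $k_\nu$ is algebraically closed, contains $R$, and has the cardinality of the continuum. We identify it with $\C$ over $R$. Every finite collection of complex varieties, maps and coherent sheaves then has reductions over almost all $k_\nu$, with the same constructible properties. We denote these reductions by the same letters, and often write $k,p$ for $k_\nu,p_\nu$. Put
$$Z=Z_\nu=W_\xi\subset X_{k_\nu},\qquad D=D_\nu=\deg Z^*_\nu,$$
where $Z$ is reduced and $\overline Z,Z^*$ are its closures in $\overline X,X^*$. By \cite{Oort}, $Z$ has pure dimension $n$.

\subsection{}\label{logcrystal}
The first de Rham cohomology of the universal abelian scheme extends to a symplectic bundle $\HH$ on $\overline X$, with a logarithmic connection and a Lagrangian subbundle $\E$. For $p>3$ it underlies a logarithmic $F$-crystal on $\overline X_k$, with $\langle Fx,Fy\rangle=p\,\sigma\langle x,y\rangle$ and $F(\E)\equiv0\bmod p$. At a boundary point with abelian part $A_0$, the slopes are those of $A_0$ together with $0$ and $1$, each repeated $g-\dim A_0$ times. See \cite[Chapters IV--VI]{FC} and \cite[\S1.3]{MP}.

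Adding such slopes does not change the invariant $c$ of a polygon. Each boundary stratum of $\overline X$ is smooth over a stratum of $X^*$, which is a moduli space of smaller genus. So the locus where the polygon lies on or above $\xi$ has codimension at least $c$ in every boundary stratum of $\overline X_k$ or $X^*_k$.

\medskip
For $1\leq i\leq g$ let $V_i$ be the primitive part of the $i$th exterior power of the standard representation of $\Sp_{2g}$. A Lagrangian $L$ induces a decreasing filtration $\mathrm{Fil}_L$ on $V_i$.

\begin{lem}\label{schubert}
Over an algebraically closed field of characteristic zero, let $\eta_i\in V_i$ be nonzero for $1\le i\le g$. Then $\{L\in\LG:\eta_i\in\mathrm{Fil}_L^{m_i}V_i\text{ for all }i\}$ has dimension at most $n$.
\end{lem}

\begin{proof}
The tuples for which this fails form a closed invariant subset of $\prod\mathbb P(V_i)$. If it is nonempty, it has a point fixed by a Borel subgroup. So we may assume that $\eta_i$ spans $\wedge^iE_i$ for an isotropic flag $E_\bullet$. The condition then reads $\dim(L\cap E_i)\geq m_i$. The Schubert cell containing $L$ has codimension $\sum_{i\le g}\dim(L\cap E_i)\geq c$.
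\end{proof}

\subsection{}
Let $\Omega_\nu$ be an algebraic closure of $k_\nu((t))$, with valuation ring $O_\nu$. Let $\Omega$, $O$ and $\WW$ be the ultraproducts of the $\Omega_\nu$, the $O_\nu$ and the $W(O_\nu)$. Absolute values, Teichm\"uller lifts, $p$th powers and the Frobenius $\sigma$ are defined componentwise; on matrices the last three act entrywise. The ring $O$ is a valuation ring containing $\Q$. The ring $\WW$ is a $\Q$-algebra in which $u=(p_\nu)$ is a nonzerodivisor, and $\WW/u=O$. The next lemma is a form of the Ax--Kochen principle.

\begin{lem}\label{transfer}
Every finitely generated $\Q[u]$-subalgebra of $\WW/u^m$ has a $\Q[u]$-homomorphism $\chi$ to $O[u]/u^m$ which is compatible with the reduction maps to $O$.
\end{lem}

\begin{proof}
By Zariski's local uniformization, $O$ is a filtered colimit of smooth $\Q$-algebras. A flat algebra which is a filtered colimit of smooth algebras modulo a nilpotent ideal of the base is itself such a colimit \cite{Stacks}. So the inclusion of our subalgebra factors through a smooth $\Q[u]/u^m$-algebra. By smoothness, the map from this algebra to $O$ lifts to $O[u]/u^m$.
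\end{proof}

\subsection{}\label{data}
For a symmetric $g\times g$ matrix $T$ put
$$U(T)=\begin{pmatrix}1&0\\T&1\end{pmatrix},\qquad\Delta=\begin{pmatrix}u&0\\0&1\end{pmatrix},$$
and let $L_0$ be the span of the first $g$ basis vectors. Fix a nonzero nonunit $\varpi\in O$. Suppose that for each $x$ in a finite set we are given a matrix
\begin{equation}\label{normalform}
\Phi_x=v_x\,\Delta\,U([T_x^p])^{-1},\qquad v_x\in\Sp_{2g}(\WW),\quad T_x\equiv0\bmod\varpi O .
\end{equation}
Assume that all $v_x$ are congruent to one symplectic matrix $v$ modulo $[\varpi^p]$. Assume also that the Newton polygon of $\Phi_x\sigma$ over $\Omega_\nu$ lies on or above $\xi$ for almost all $\nu$.

The letter $K$ will run through the sets of $n+1$ of the $d$ coordinates of a symmetric matrix, and $T_K$ denotes the corresponding projection of $T$.

\begin{prop}\label{relation}
There are integers $l,\delta$, depending only on $\xi$, with the following property. For each $K$ there is a nonzero polynomial of degree at most $\delta$ over $\Omega$, in $l$ blocks $Y_0,\ldots,Y_{l-1}$ of $n+1$ variables, which for every $x$ has a zero with
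$$|Y_j-T_{x,K}^{p^j}|\leq|\varpi|^{p^{j+1}/2}\qquad(0\leq j<l).$$
\end{prop}

\begin{proof}
Fix $x$ for the moment, and put
$$h_j=U([T_x^{p^j}])^{-1}\sigma^j(v_x),\qquad \Pi_{j,b}=\Delta h_{j+1}\Delta\cdots h_{j+b-1}\Delta .$$
Up to invertible factors at both ends, $\Pi_{j,b}$ is a Frobenius twist of the matrix of $(\Phi_x\sigma)^b$. So the largest power $u^{a_b}$ dividing its action on $V_i$ does not depend on $j$. The slopes on $V_i$ are at least $\xi(i)$. Katz's sharp slope estimate \cite[1.5.1]{Katz} therefore gives $a_b\geq(b-\dim V_i)\xi(i)$. Since $m_i-1<\xi(i)$, there is $b_0$, depending only on $\xi$, such that $a_{b+1}-a_b\geq m_i$ for some $b\leq b_0$. Fix $l>cb_0$. We have shown:
\begin{itemize}
\item[$(*)$] for all $i\le g$ and $0\le j<l-b_0$ there is $1\le b\leq b_0$ such that, on $V_i$,
$$\ord_u(\Delta h_j\Pi_{j,b})\geq\ord_u(\Pi_{j,b})+m_i.$$
\end{itemize}

We now pass from $\WW$ to $O[[u]]$. Put $\pi_j=\varpi^{p^j/2}$. The orders in $(*)$ are at most $g(b_0+1)$; take $m$ larger than this. Apply Lemma \ref{transfer}, for all $x$ at once, to a subalgebra containing the entries of the matrices above, the quotients which witness the stated congruences and divisibilities, and the elements $\theta_j=[\varpi^{p^j/2m}]$ for $j\leq l$. By the binomial theorem $\chi([\varpi^{p^j}])=\chi(\theta_j)^{2m}$ is divisible by $\pi_j$. Lift the resulting symplectic matrices to $O[[u]]$, keeping their congruences. We obtain matrices $w_j$, coming from $\sigma^j(v)$ and independent of $x$, and for each $x$ new matrices
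$$h_j=U(\widetilde T_j)^{-1}\varepsilon_jw_j\in\Sp_{2g}(O[[u]]),$$
with $\widetilde T_j\equiv0\bmod\pi_j$, $\widetilde T_j\equiv T_x^{p^j}\bmod u$ and $\varepsilon_j\equiv1\bmod\pi_{j+1}$. They satisfy $(*)$, since $\chi$ preserves reductions modulo $u$ and hence the orders in question.

Next we make $\widetilde T_j$ constant in $u$ and remove $\varepsilon_j$. Put $q_l=1$. Given $q_{j+1}\equiv1\bmod\pi_{j+1}$, there is a unique symmetric matrix $T_j'$ over $O$ such that
$$h_jq_{j+1}=q_j'h_j',\qquad h_j'=U(T_j')^{-1}w_j,$$
with $q_j'$ stabilizing $L_0$ modulo $u$. It satisfies $T_j'\equiv T_x^{p^j}\bmod\pi_{j+1}$, and $q_j'\equiv1\bmod\pi_j$. Then $q_j=\Delta q_j'\Delta^{-1}$ lies in $\Sp_{2g}(O[[u]])$ and is congruent to $1$ modulo $\pi_j$, so the recursion continues down to $j=0$. Replacing the $h_j$ by the $h_j'$ changes the products in $(*)$ only by invertible factors at both ends. Thus $(T_0',\ldots,T_{l-1}')$ lies in the set $\mathcal Z\subset(\Omega^d)^l$ of tuples for which the matrices $U(T_j')^{-1}w_j$ satisfy $(*)$. This set does not depend on $x$.

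Fix $T'_{j+1},\ldots,T'_{l-1}$ with $j<l-b_0$. For given $i$ and $b$, let $\eta_i$ be a nonzero column of the leading coefficient in $u$ of $w_j\Pi_{j,b}$ on $V_i$. The inequality in $(*)$ forces $\eta_i\in\mathrm{Fil}^{m_i}_LV_i$ for $L=U(T_j')L_0$. By Lemma \ref{schubert}, $T_j'$ is confined to a set of dimension at most $n$. Hence
$$\dim\mathcal Z\leq n(l-b_0)+db_0<(n+1)l.$$
So the projection of $\mathcal Z$ to the coordinates in $K$ lies in a hypersurface. Its degree can be bounded in terms of $\xi$, because $\mathcal Z$ belongs to a constructible family parametrized by finitely many coefficients of the $w_j$.
\end{proof}

Call a polynomial over $\Omega$ \emph{primitive} if its largest coefficient has absolute value $1$.

\begin{cor}\label{tree}
There is an integer $N$, depending only on $\xi$, with the following property. Suppose that the $x$ in \ref{data} are the vertices of a rooted tree whose leaves are all at level $N$. Let $r_0,\ldots,r_N$ be absolute values of elements of $O$ with $r_{t+1}\leq|\varpi|r_t$ and $r_N\geq|\varpi|^{p/2}$. Suppose that $|T_{x'}-T_x|\leq r_t$ whenever $x$ has level $t$ and $x'$ is a child of $x$. Then there are a vertex $y$, of some level $t<N$, and primitive polynomials $P_K$ of degree at most $\delta$, such that
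$$|P_K(T_{y',K})|\leq r_{t+1}\quad\text{for all $K$ and all children $y'$ of $y$.}$$
\end{cor}

\begin{proof}
To a vertex $x$ of level $t$ attach the polydisc given by $|Y_j-T_{x,K}^{p^j}|\leq r_t^{p^j}$ for $0\le j<l$. These polydiscs shrink as one goes down the tree. Say that a polynomial \emph{meets} $x$ if it has a zero in this polydisc. The polynomial of Proposition \ref{relation} meets every vertex. Consider it together with its nonzero coefficients with respect to $Y_0$, their nonzero coefficients with respect to $Y_1$, and so on, for all $K$. The number of these polynomials is bounded by some $N_0$ depending only on $\xi$. Put $N=2N_0+2$.

Start at the root. If one of our polynomials meets the current vertex but misses one of its grandchildren, move to that grandchild. This can happen at most $N_0$ times. We reach a vertex $x$, of level $t-1\leq N-2$, such that each of our polynomials which meets $x$ meets all its grandchildren. Let $y$ be a child of $x$.

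For given $K$, choose one of our polynomials $Q(Y_j,\ldots,Y_{l-1})$ meeting $x$, with $j$ maximal. Write $Q=\sum Y_j^\alpha Q_\alpha$, omitting zero terms. The $Q_\alpha$ have no zero in the polydisc of $x$, so their constant Taylor coefficients dominate there. Hence on the polydisc of $y$ we have
$$|Q_\alpha/\beta_\alpha-1|\leq(r_t/r_{t-1})^{p^{j+1}}\leq r_{t+1}^{p^j}$$
for suitable constants $\beta_\alpha\ne0$. Scale $Q$ so that $\max|\beta_\alpha|=1$. Since $Q$ meets each child $y'$ of $y$, we get $|\sum\beta_\alpha T_{y',K}^{\alpha p^j}|\leq r_{t+1}^{p^j}$. Take $P_K(Y)=\sum\beta_\alpha^{1/p^j}Y^\alpha$.
\end{proof}

\section{Facts about period maps}

In this section $S\subset X_\C$ is closed and Hodge generic, of dimension at most $c$. We view the Siegel space $\mathfrak H_g$ as an open subset of $\LG(\C)$.

\begin{fact}\label{AS}
Let $\mathcal Y\subset\LG$ be an algebraic subset of dimension at most $n$. In the intersection of $\mathcal Y$ with the preimage of $S$ in $\mathfrak H_g$, every Hodge generic point is isolated.
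\end{fact}

Indeed, a component of positive dimension has larger dimension than expected. By the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT} it maps into a proper weakly special subvariety of $X$. Since $\mathrm{PGSp}_{2g}$ is simple, a proper weakly special subvariety through a Hodge generic point is that point.

\subsection{}\label{colength}
We make this uniform by the usual noetherian argument on jets. Let $\mathcal F\to\overline X$ be the bundle of symplectic bases of $\HH$ whose first $g$ vectors span $\E$. Given such a basis at $y\in X$, parallel transport to $y$ identifies $\E$ with $U(T)L_0$. The entries of $T$ form a system of parameters of $\widehat{\mathcal O}_{X,y}$. In \'etale coordinates, their Taylor coefficients are regular functions on $\mathcal F|_X$.

Let $\mathcal P$ be the product of projective spaces which parametrizes tuples $(P_K)$ of nonzero polynomials of degree at most $\delta$. To a point of $\mathcal F|_X\times\mathcal P$ attach the ideal
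$$\mathfrak a=I_S+(P_K(T_K))_K\subset\widehat{\mathcal O}_{X,y}.$$
By Nakayama's lemma, $\mathfrak a$ has colength greater than $\kappa$ if and only if $\mathfrak a+\mathfrak m_y^{\kappa+1}$ does. These are Zariski closed conditions which decrease with $\kappa$. So for some $\kappa\geq1$ they are equivalent to infinite colength. The common zeros of the $P_K$ form a set of dimension at most $n$, so by Fact \ref{AS} the colength is finite when $y$ is Hodge generic. By Chevalley's theorem there is a proper closed subset $\Sigma\subset S$ such that
\begin{equation}\label{bound}
\dim\widehat{\mathcal O}_{X,y}/(\mathfrak a+\mathfrak m_y^{\kappa+1})\leq\kappa\qquad\text{whenever }y\in X\setminus\Sigma.
\end{equation}

The last step of the next proof follows the method of multiplicity operators of Binyamini and Novikov \cite{BN}.

\begin{prop}\label{loj}
Let $B\subset\overline X_\C$ be a reduced divisor containing $\Sigma$ and the boundary. There is an integer $m$ such that, for almost all $\nu$, every arc $\gamma:\operatorname{Spec}k[[t]]\to\overline Z$ centered at a $k$-point of $B$ satisfies
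$$\ord_\gamma I_{\overline S}\leq m\ord_\gamma I_B.$$
If $B$ contains the support of an ample divisor, then $(S\setminus B)\cap Z$ is finite for almost all $\nu$.
\end{prop}

\begin{proof}
The second assertion follows from the first. A complete curve in $\overline S\cap\overline Z$ not contained in $B$ would meet $B$, and a branch at such a point would violate the inequality.

Cover $\overline X$ by finitely many affine charts. We require that on each of them $\mathcal F$ is trivial, $B$ has an equation $b$, and there are \'etale coordinates $z_1,\ldots,z_d$, some of which define the boundary components. Below, $C$ denotes various constants depending only on these data, $S$, $\delta$ and $\kappa$. Let $e$ be an integer much larger than all of them, and put $m=e(\kappa+1)^{N+1}$.

Suppose that for almost all $\nu$ some arc violates the inequality. We may assume that these arcs lie in one chart. Their generic points lie outside $B$. Put
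$$\tau=|b(\gamma)|\in(0,1),\qquad\rho_j=\tau^{e(\kappa+1)^j},\qquad r_j=\rho_j/\tau,\qquad|\varpi|=r_0.$$

\emph{A tree of points.} Each $t'\in O_\nu$ with $|t'-t|<|t|$ gives a point $\gamma(t')\in\overline Z(O_\nu)$. At this point $|b|=\tau$, and the equations of $\overline S$ have absolute value at most $\tau^m$. For $\theta<|t|$, the image of the closed disc of radius $\theta$ about $t'$ has diameter
$$\max_{a,\ i\geq1}|z_a^{[i]}(t')|\,\theta^i$$
in the coordinates $z$. Here $z_a^{[i]}\in k[[t]]$ is the $i$th Hasse derivative of $z_a\circ\gamma$. This diameter does not depend on $t'$. As $\theta$ goes from $0$ to $|t|$, it increases continuously from $0$ to $|z(\gamma(t))-z(\gamma(0))|$, which is at least $\tau$. So each $\rho_j$ is the diameter for some radius $\theta_j\in|t|^\Q$.

On a disc of radius $\theta_j$, some coordinate $z_a$, after translation and scaling, reduces to a nonconstant polynomial. So the disc contains $\kappa+1$ points at which the values of $z_a$ have mutual distances exactly $\rho_j$. Take these as the children of its center. Starting from $t$, we obtain a tree of depth $N$. In the ultraproduct it is a finite tree of $O$-points $x$.

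\emph{Their crystals.} Let $M_x$ be the value of the crystal of \ref{logcrystal} on the Teichm\"uller lift of $x$. The coordinates defining the boundary have absolute value at least $\tau$ at $x$. So all the $x$ agree modulo $\varpi$ as logarithmic morphisms. The ring $W(O_\nu)/[\varpi^p]$ has no $p$-torsion, and its ideal $(p,[\varpi])$ has divided powers. Hence the $M_x/[\varpi^p]$ are canonically identified, compatibly with $F$ and the pairing. Modulo $p$, the identification is the Taylor series of the connection, truncated in degree $p$.

At the root choose a symplectic basis whose first $g$ vectors reduce to a basis of $\E$. Transport it, and lift it to a symplectic basis of each $M_x$. Then $\E_x=U(T_x)L_0$ with $T_x\equiv0\bmod\varpi$, and $|T_{x'}-T_x|\leq r_j$ for the children $x'$ of a vertex $x$ of level $j$. Let $\Phi_x$ be the matrix of $F$. Since $F$ kills $\E_x$ modulo $p$, we have $\Phi_xU([T_x^p])=v_x\Delta$ with $v_x$ integral, and the pairing shows that $v_x$ is symplectic. The $\Phi_x$ agree modulo $[\varpi^p]$, hence so do the $v_x$. We are thus in the situation of \ref{data}, and Corollary \ref{tree} gives a vertex $y$ of some level $j$ and polynomials $P_K$.

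Put $\rho=\rho_j$ and $\zeta=z-z(y)$. Change the basis at $y$ by $U(T_y)$ and translate the $P_K$ by $T_y$. We obtain an $O$-point of $\mathcal F\times\mathcal P$ over $y$. The Taylor coefficients of degree $i<p$ of the transport have absolute value at most $\tau^{-i}$. So for a child $y'$ of $y$, the difference $T_{y'}-T_y$ agrees, up to $(\rho/\tau)^{\kappa+1}$, with the value at $\zeta(y')$ of the degree $\kappa$ Taylor polynomial of the series $T$ of \ref{colength}.

\emph{The contradiction.} Let $G$ run through the equations of $\overline S$ and the series $P_K(T_K)$. Consider the Taylor polynomials of degree $\kappa$ of the products $\zeta^\alpha G$ with $|\alpha|\le\kappa$, and take them as the columns of a matrix with $M=\binom{d+\kappa}{d}$ rows. By what we have shown, each column has absolute value at most $\tau^{-C}\rho^{\kappa+1}$ at each $\zeta(y')$.

The entries of the matrix are values of fixed regular functions on an affine chart of $\mathcal F\times\mathcal P$ with $b$ inverted. So they are bounded by $\tau^{-C}$. By (\ref{bound}), the minors of size $M-\kappa$ generate the unit ideal there. So one of them has absolute value at least $\tau^C$ at our point.

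Let $\zeta_a$ be the coordinate which separates the children of $y$. For reasons of dimension, the span of the $M-\kappa$ columns of this minor contains a primitive polynomial $f$ of degree at most $\kappa$ in $\zeta_a$ alone. By Cramer's rule, its coefficients with respect to these columns are bounded by $\tau^{-C}$. Hence $|f|\leq\tau^{-C}\rho^{\kappa+1}$ at $\kappa+1$ points of $O$ with mutual distances $\rho$. Lagrange interpolation gives $1\leq\tau^{-C}\rho\leq\tau^{e-C}$, which is absurd.
\end{proof}

\section{Cycle classes of Newton strata}

Put $\lambda_j=c_j(\E)$. For the supersingular polygon, the next lemma is due to van der Geer and Harashita \cite{vdGH}. Our proof adapts the work of Lau \cite{Lau} and Brokemper \cite{Brok} on truncated displays.

\begin{lem}\label{taut}
For $p>3$, the class of $\overline Z$ in $\mathrm{CH}^c(\overline X_k)_\Q$ is a polynomial in the $\lambda_j$.
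\end{lem}

\begin{proof}
In this proof $u=p$. Evaluate the crystal on $W(\mathcal O_{\overline X_k})$, with the Teichm\"uller logarithmic structure. Consider symplectic bases whose first $g$ vectors reduce to a basis of $\E$. In such a basis $F$ has matrix $v\Delta$ with $v$ symplectic. This holds for bases coming from a local Frobenius lift, and a change of basis $h$ replaces $v$ by $h^{-1}v\,\Delta\sigma(h)\Delta^{-1}$, which is integral because $\sigma V=p$.

Let $G_m$ be the smooth $k$-group $\Sp_{2g}(W_m)$, and let $\mathcal G\subset G_{m+1}$ be the preimage of the stabilizer of $L_0$. We have defined a morphism $f:\overline X_k\to[G_m/\mathcal G]$.

This morphism is smooth on $X_k$. To see this, identify the tangent space at $v$ with $\bigoplus_{a<m}V^a\mathfrak{sp}_{2g}$ by right translation. An element $\eta$ of $\operatorname{Lie}\mathcal G$ with lower left block $\eta_-$ maps to $-\eta+\mathrm{Ad}(v)V^{-1}\eta_-$, and the second term lowers $a$. In a basis horizontal to first order, $F$ is constant to first order. So a tangent vector of $X$ with Kodaira--Spencer class $T$ maps to $U([\epsilon T])^{-1}v$. These vectors and the parabolic subalgebra span the summand $a=0$. Surjectivity follows by induction on $a$.

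For large $m$, the Newton polygon of $v\Delta\sigma$ depends only on $v\bmod p^m$ \cite{Vasiu}. Consider the closed invariant subset of $G_m$ where it lies on or above $\xi$, and let $\mathcal W$ be the union of those components which meet the image of $X_k$. By smoothness, $\mathcal W$ has pure codimension $c$ and pulls back to $Z$ with multiplicity one. By \ref{logcrystal}, the part of $f^{-1}\mathcal W$ in the boundary has codimension greater than $c$. So $[\overline Z]=f^*[\mathcal W]$.

The group $\mathcal G$ is an extension of $\mathrm{GL}_g$ by a smooth connected unipotent group. Hence the quotient of the rational Chow ring of $[G_m/\mathcal G]$ by the Chern classes of the standard representation of $\mathrm{GL}_g$ is $\mathrm{CH}^*(G_m)_\Q=\mathrm{CH}^*(\Sp_{2g})_\Q=\Q$. By induction on the degree, these Chern classes generate the ring. They pull back to the $\lambda_j$.
\end{proof}

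\begin{prop}\label{positive}
If $S\subset X_\C$ is Hodge generic of dimension $c$, then $\lim\,[\overline S]\cdot[\overline Z]/D>0$.
\end{prop}

\begin{proof}
Let $\mathcal L$ be the tautological bundle on $\LG$. Sending $c_j(\mathcal L^\vee)$ to $\lambda_j$ defines a ring homomorphism $H^*(\LG,\Q)\to H^*(\overline X_\C,\Q)$, which multiplies top degree integrals by a positive constant \cite{Mumford}. Let $s_w$ be the images of the Schubert classes. Intersection numbers of polynomials in the $\lambda_j$ with $\overline X$ or $\overline S$ are the same over $\C$ as over $k_\nu$. By Lemma \ref{taut} and the duality of Schubert classes,
$$[\overline S]\cdot[\overline Z]=C_0\sum_{\operatorname{codim}w=c}(s_w\cdot\overline S)\,(s_{w^\vee}\cdot\overline Z),$$
with $C_0>0$ independent of $\nu$. The numbers $s_{w^\vee}\cdot\overline Z$ are $O(D)$, and $D$ is a fixed linear combination of them. It is therefore enough to prove that $\lim s_{w^\vee}\cdot\overline Z/D\geq0$ and that $s_w\cdot\overline S>0$.

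For the first inequality, let $\mathcal C\subset\HH$ be the image of $F$ modulo $p$. It is a Lagrangian subbundle isomorphic to the Frobenius pullback of $\E^\vee$, so $c_j(\mathcal C^\vee)=p^j\lambda_j$. Let $\mathcal B\to\overline X$ be the bundle of complete symplectic flags in $\HH$, with a fixed ample class $h$. In $\mathcal B|_{\overline Z}$ consider the locus where $\mathcal C$ lies in the Schubert variety of type $w^\vee$ of the flag. It is a fiber bundle over $\overline Z$, so it has the expected codimension $n$. Its class is given by a universal polynomial in the Chern classes of $\mathcal C^\vee$ and of the flag, which represents the Schubert class when the latter are set to zero \cite{FP}. Intersecting with $h^{g^2}$ gives
$$0\leq C_1\,p^n\,(s_{w^\vee}\cdot\overline Z)+O(p^{n-1}D),$$
where $C_1>0$ is the degree of a fiber of $\mathcal B$. This proves the first inequality.

The number $s_w\cdot\overline S$ is the integral over $S$ of the corresponding polynomial $\omega_w$ in the Chern forms of the Hodge metric; see \cite{Mumford} and \cite[Theorem 5.20]{Kollar}. At the base point of $\mathfrak H_g$, the form $\omega_w$ equals the form on $\LG$ which represents the Schubert class and is invariant under the compact symplectic group. That form is the average of the translates of a Schubert variety $\mathcal Y_w$ by the compact group. By the Iwasawa decomposition, these are all its translates by $\Sp_{2g}(\C)$. Thus $\omega_w$ is nonnegative on every complex $c$-plane, and positive on a plane transversal to some translate of the smooth locus $\mathcal Y_w^\circ$. By invariance this holds at every point of $\mathfrak H_g$.

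Let $S^\dagger\subset\mathfrak H_g$ lift a neighborhood of a smooth Hodge generic point of $S$. The manifold $\{(y,\alpha):y\in S^\dagger\cap\alpha\mathcal Y_w^\circ\}$ has the dimension of $\Sp_{2g}(\C)$. By Fact \ref{AS}, its projection to this group has a fiber with an isolated point. So the projection is a local isomorphism somewhere, and there the intersection is transversal. Hence $\int_S\omega_w>0$.
\end{proof}

\section{The intersection form associated to Newton strata}

In this section all closed sets, ideals and divisors on $X^*$ and its models are defined over $\C$. Only $Z$ varies with $\nu$.

\subsection{}\label{hecke}
An element $\alpha\in\Sp_{2g}(\Q)$ gives two finite \'etale maps $\pi_1,\pi_2:X'\to X$ from a moduli space of higher level, induced by the identity and by $\alpha$. They extend to finite maps of minimal compactifications, with $\pi_1^*H=\pi_2^*H$. The two pullbacks of the universal abelian scheme are isogenous, so $\pi_1^{-1}Z=\pi_2^{-1}Z$ for almost all $\nu$. A \emph{Hecke translate} of an irreducible closed set $V$ is the image under $\pi_2$ of a component $V^\sharp$ of $\pi_1^{-1}V$.

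\begin{lem}\label{components}
The components of $Z$ contained in a fixed proper closed subset of $X$ have total degree $o(D)$.
\end{lem}

\begin{proof}
For a closed set $V$, let $m(V)$ be the limit of this total degree divided by $D$. Suppose that $V\neq X$ is irreducible, of minimal dimension with $m(V)>0$. By minimality, $m$ is additive on distinct irreducible sets of this dimension, and is not changed by removing proper closed subsets from them. For a Hecke translate $V'$, the maps $V^\sharp\to V$ and $V^\sharp\to V'$ are finite \'etale over dense open sets. Pullback along either multiplies $m$ and the degree by the same factor. So $m(V')\geq m(V')/\deg V'=m(V)/\deg V$. There are infinitely many translates, because Hecke orbits are dense. This contradicts $m\leq1$.
\end{proof}

\subsection{}\label{form}
A \emph{divisor} will mean a divisor on a smooth projective variety $\widetilde X$ with a birational morphism to $X^*$. We identify it with its pullbacks to higher models. It \emph{lies over} $V\subset X^*$ if its support maps into $V$. A nonzero ideal $I$ defines an effective divisor $E_I$, and we write $E_V$ for $E_{I_V}$.

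Choose a dense open $X_0\subset X$ over which $\widetilde X\to X^*$ is an isomorphism, and let $\widetilde Z$ be the closure of $Z\cap X_0$ in $\widetilde X$. Put
$$Q(L_1,\ldots,L_n)=\lim\,(L_1\cdots L_n\cdot\widetilde Z)/D.$$
Degrees of subvarieties of $X_0$ in two fixed projective embeddings are comparable. So the limit is finite, and by Lemma \ref{components} it does not depend on $X_0$ or $\widetilde X$. We have $Q(H^n)=1$, where exponents denote repeated arguments.

We shall often use the following positivity. Suppose that general members of linear systems in the classes $L_2,\ldots,L_n$ successively cut any given subvariety properly, as happens when they are base point free. Then $Q(E,L_2,\ldots,L_n)\geq0$ for effective $E$, because we may take $X_0$ disjoint from $E$.

Call a proper closed set $V\subset X^*$ \emph{null} if $Q(E,L_2,\ldots,L_n)=0$ for all $E$ lying over $V$ and all $L_i$. Closed subsets and finite unions of null sets are null. This is an algebraic version of the vanishing of generalized Lelong numbers \cite{Demailly}.

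\begin{prop}\label{null}
Every closed subset of $X^*$ of dimension less than $c$ is null.
\end{prop}

The proof occupies the rest of the section.

\begin{lem}\label{index}
Let $E=E_I$, and let $A=MH-E$ be base point free. If $Q(E,H^a,A^{n-1-a})=0$ for all $a$, then the zero set of $I$ is null.
\end{lem}

\begin{proof}
Let $L$ be very ample on a sufficiently high model, and choose $M'$ with $M'H-L$ effective. Let $X_0$ avoid this divisor and $E$. On an irreducible surface meeting $X_0$, the form $\langle x,y\rangle=(xH)(yH)/H^2-xy$ is positive semidefinite by the Hodge index theorem. We have $\langle L,L\rangle\leq M'^2H^2$ and $\langle E,E\rangle\leq M(EH)-E^2=EA$. Hence
$$0\leq EL\leq M'\bigl(EH+\sqrt{(EA)\,H^2}\bigr).$$
Sum this over the components of a general cycle in the class $H^aA^bL^{t-1}\cdot\widetilde Z$, where $a+b+t=n-1$, and use the Cauchy--Schwarz inequality. By induction on $t$ we get $Q(E,H^a,A^b,L^t)=0$.

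A prime divisor $E'$ over the zero set of $I$ satisfies $0\le E'\leq E$. So $Q(E',L^{n-1})=0$ for all ample $L$. By polarization, $Q(E',\cdot,\ldots,\cdot)=0$.
\end{proof}

\subsection{}\label{mass}
We argue by induction. Fix $e<c$, and assume that all closed sets of dimension less than $e$ are null. Let $V$ have pure dimension $e$, and let $E$ lie over $V$. If $E'$ lies over a closed set $V'$ containing no component of $V$, then
\begin{equation}\label{disjoint}
Q(E,E',\ldots)=0,\qquad\text{and in particular}\qquad Q(E,H,\ldots)=0.
\end{equation}
Indeed, after blowing up $I_V+I_{V'}$, a prime divisor over $V$ and a prime divisor over $V'$ are disjoint unless one of them lies over the null set $V\cap V'$.

Let $I$ be an ideal whose zero set has the components of $V$ among its components. Let $E_{I,V}$ be the divisor of the intersection of the corresponding primary components of $I$, and put
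$$\mu(I,V)=Q\bigl(E_{I,V},(-E_{I,V})^{n-1}\bigr),\qquad\mu(V)=\mu(I_V,V).$$
By (\ref{disjoint}), this number is additive in the components of $V$, and depends only on the part of $E_{I,V}$ which dominates them. For large $M$ we have
$$\mu(I,V)=M^n-Q\bigl((MH-E_{I,V})^n\bigr),$$
with $MH-E_{I,V}$ base point free. So $\mu(I,V)$ is nonnegative and increases with the dominating part of $E_{I,V}$. It is homogeneous of degree $n$ in $E_{I,V}$. By Lemma \ref{index}, $V$ is null if $\mu(V)=0$.

Now let $Y$ be the closure of a stratum of $X^*$, possibly $X^*$ itself. By \ref{logcrystal}, $\dim(Z^*\cap Y)\leq n_0$, where $n_0=\dim Y-c$. If $n_0<0$ then $Y$ is null, so we assume $n_0\geq0$. Choose $M_0\ge1$ such that $I_Y(M_0H)$ is globally generated. The next lemma is a B\'ezout inequality in which the smallest degree is omitted.

\begin{lem}\label{bezout}
Let $r=\dim Y-e$, and let $F_1,\ldots,F_r$ be sections of $a_1H,\ldots,a_rH$ with $M_0\leq a_1\leq\cdots\leq a_r$. Let $V$ be a union of $e$-dimensional components of $Y\cap\{F_1=\cdots=F_r=0\}$. Then $\mu(V)\leq M_0^n\,a_2\cdots a_r$.
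\end{lem}

\begin{proof}
Note that $r\geq n_0+1$. Put $I=I_Y+(F_1,\ldots,F_r)$, $E=E_{I,V}$ and $G_j=a_jH-E_I$. As $\mu(V)\leq\mu(I,V)$, we bound the latter.

In the class $G_j$ take the linear system generated by $I_Y$ and $F_1,\ldots,F_j$. General members of the systems $G_r,\ldots,G_{j+1}$ have no common zero on its base locus, because $I$ generates $\mathcal O(-E_I)$. So general members of $G_r,G_{r-1},\ldots$ successively cut any subvariety properly, and the positivity in \ref{form} applies to them.

If $Y=X^*$, then $n_0=n$, and (\ref{disjoint}) gives
$$\mu(I,V)=Q(E,G_r,\ldots,G_{r-n+2})\leq Q(a_{r-n+1}H,G_r,\ldots,G_{r-n+2}).$$
Replacing each $G_j$ by $a_jH$, smallest index first, can only increase this. So it is at most $a_{r-n+1}\cdots a_r$.

Suppose that $Y\neq X^*$, and put $t=n-1-n_0\ge0$. The classes $A=M_0H-E_Y$ and $A'=MH-E$ are base point free for large $M$, and $E_Y-E$ is effective. Put $\mu_b=Q(E,A^b,A'^{\,n-1-b})$, so that $\mu_0=\mu(I,V)$. For $b<t$, (\ref{disjoint}) gives
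$$\mu_{b+1}-\mu_b=Q(E_Y-E,A^b,A'^{\,n-1-b})-M^{n-1-b}\,Q(E_Y,A^b,H^{n-1-b}).$$
The first term is nonnegative. The second vanishes, because $E_Y\cap\widetilde Z$ maps into $Z^*\cap Y$ and $n-1-b>n_0$. Therefore
\begin{align*}
\mu(I,V)\leq\mu_t&=Q(E,A^t,G_r,\ldots,G_{r-n_0+1})\\
&\leq Q(M_0H,A^t,G_r,\ldots,G_{r-n_0+1})\leq M_0^{t+1}a_{r-n_0+1}\cdots a_r.\qedhere
\end{align*}
\end{proof}

The group $\Sp_{2g}(\mathbb Z/3)$ preserves $Z$ and permutes the strata of a given genus transitively. So we may assume that $Y$ comes from the standard component $\mathfrak H_{g_0}$, where $1\le g_0\leq g$. Let $V\subset Y$ be irreducible of dimension $e$ and meet the open stratum. Let $V^\dagger$ be an irreducible component of its preimage in $\mathfrak H_{g_0}$. For $\alpha\in\Sp_{2g_0}(\Q)\subset\Sp_{2g}(\Q)$, the closure $V_\alpha$ of the image of $\alpha V^\dagger$ is a Hecke translate of $V$.

\begin{lem}\label{translate}
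If $\mu(V)>0$, there is $\epsilon>0$ with $\mu(V_\alpha)\geq\epsilon\deg V_\alpha$ for all such $\alpha$.
\end{lem}

\begin{proof}
The form $Q$ can be defined on the normalization of $X^*$ in any finite \'etale cover of $X$, using the preimage of $Z$. Closed sets of dimension less than $e$ are null there too, by Lemma \ref{index}. Let $\mathrm e(I,V)$ be the Samuel multiplicity of $I$ at the generic point of $V$, multiplied by $\deg V$. Under a Galois cover, both $\mu(I,V)$ and $\mathrm e(I,V)$ are multiplied by the degree and shared equally among the components above $V$. So their ratio is unchanged when we pull back $I$ and pass to one such component. By taking Galois closures, this holds for all covers.

Let $V^\sharp$ be the closure of the image of $V^\dagger$ in the minimal compactification of $X'$. The maps $\pi_1$ and $\pi_2$ define the same form $Q$ there. We claim that
\begin{equation}\label{compare}
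C^{-1}\pi_1^*E_V\leq\pi_2^*E_{V_\alpha}\leq C\,\pi_1^*E_V
\end{equation}
over the generic point of $V^\sharp$, with $C$ independent of $\alpha$. Both $\mu$ and $\mathrm e$ are monotone and homogeneous, so the claim gives
$$\frac{\mu(V_\alpha)}{\deg V_\alpha}\geq\frac{\mu(V_\alpha)}{\mathrm e(I_{V_\alpha},V_\alpha)}\geq C^{-n-d}\frac{\mu(V)}{\mathrm e(I_V,V)},$$
as required.

If $g_0=g$, the claim holds with $C=1$ because $\pi_1$ and $\pi_2$ are \'etale. Otherwise write a point of $\mathfrak H_g$ as $\left(\begin{smallmatrix}\tau&z\\z^t&w\end{smallmatrix}\right)$ with $\tau\in\mathfrak H_{g_0}$. Let $\psi$ be the minimum, on nonzero integer vectors, of the positive definite form
$$\operatorname{Im}w-(\operatorname{Im}z)^t(\operatorname{Im}\tau)^{-1}(\operatorname{Im}z).$$
In a toroidal chart with boundary coordinates $t_j$, this form is $-\sum q_j\log|t_j|$ up to a bounded term. Here the $q_j$ are rational semidefinite forms generating the cone, times a fixed constant. The preimage of $Y$ is the union of the strata $\{t_j=0,\ j\in J\}$ for which $\sum_{j\in J}q_j$ is definite. Both $\psi$ and $-\log|I_Y|$ are therefore comparable with $\max_J\min_{j\in J}(-\log|t_j|)$. The multiplicative constants depend only on $\overline X$, and additive constants do not matter.

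The coordinate $\tau$ gives a local holomorphic retraction of $X^*$ onto the stratum. So near a general point of $V$, the function $-\log|I_V|$ is comparable, in the same sense, with
$$\min\bigl(\psi,\,-\log\operatorname{dist}(\tau,V^\dagger)\bigr).$$
The same holds for $V_\alpha$ and $\alpha V^\dagger$. The element $\alpha$ preserves $\psi$ and acts isometrically on $\tau$. This proves (\ref{compare}).
\end{proof}

\begin{fact}[{Walsh \cite[Theorem 1.3]{Walsh}, refining Chardin and Philippon}]\label{walsh}
An irreducible variety $V\subset\C^y$ of codimension $r$ is a component of the zero set of $r$ polynomials whose degrees have product at most $C_y\deg V$, where $C_y$ depends only on $y$.
\end{fact}

\begin{proof}[Proof of Proposition \ref{null}]
It remains to show that $\mu(V)=0$ for $V$ as above. Suppose not, and take $\epsilon$ from Lemma \ref{translate}. Let $y=\dim Y$, choose a finite linear projection $\phi:Y\to\mathbb P^y$, and let $a$ be a large integer.

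Suppose that $e=0$. The points $V_\alpha$ are Zariski dense in $Y$. So we can choose $\binom{a-1+y}{y}$ of them whose images impose independent conditions on forms of degree $a-1$. The ideal sheaf of these images is $a$-regular, so they are isolated zeros of $y$ forms of degree $a$. Lemma \ref{bezout} gives $\epsilon a^y/y!\leq M_0^na^{y-1}$, which fails for large $a$.

Suppose that $e>0$, and let $\Gamma\subset\Sp_{2g_0}(\mathbb Z)$ be the level subgroup. The stabilizer $\Lambda$ of $V^\dagger$ in $\Gamma$ is infinite, because bounded holomorphic functions on an irreducible algebraic variety are constant. By Moore's ergodicity theorem \cite{Moore}, $\Gamma\beta\Lambda$ is dense in $\Sp_{2g_0}(\mathbb R)$ for almost every $\beta$. For such $\beta$ the image of $\beta V^\dagger$ is dense in $Y$. So finitely many points of $\beta V^\dagger$ have images in $\mathbb P^y$ which lie on no hypersurface of degree $a$. This remains true when $\beta$ is replaced by a nearby rational $\alpha$.

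Thus every hypersurface containing the irreducible variety $\phi(V_\alpha)$ has degree greater than $a$. Apply Fact \ref{walsh} to $\phi(V_\alpha)$, whose degree is at most $\deg V_\alpha$, and pull back the equations. Lemmas \ref{bezout} and \ref{translate} give
$$\epsilon\deg V_\alpha\leq\mu(V_\alpha)\leq M_0^nC_y\deg V_\alpha/a,$$
which again fails for large $a$.
\end{proof}

\section{The proof}

\emph{Step 1: The excess contribution.} Let $S$ be as in Theorem \ref{count}. Choose a reduced divisor $B\subset\overline X_\C$ which does not contain $S$. We require that it contain the boundary, the set $\Sigma$ of \ref{colength}, the singular locus of $S$, the set $\overline S\setminus S$ and the support of an ample divisor. We prove the theorem for $\overline S\setminus B$. Any smaller dense open set contains another set of this form, and intersection multiplicities are positive, so the theorem follows for it as well. Enlarging $R$ does no harm.

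We work along a sequence as in \ref{ultra}. By Proposition \ref{loj}, $(\overline S\setminus B)\cap Z$ is finite. By Proposition \ref{positive}, it suffices to prove that
\begin{equation}\label{goal}
[\overline S]\cdot[\overline Z]=\sum_{x\notin B}i(x;S\cdot Z)+o(D).
\end{equation}

Let $j:\widetilde S\to\overline X$ be a projective resolution of $\overline S$ over $\C$ which is an isomorphism outside $B$. Let $G\subset\widetilde S\times\overline X$ be its graph, and put $Z'=\widetilde S\times\overline Z$, which has pure dimension $d$. By \cite[Proposition 6.1]{Fulton},
$$[\overline S]\cdot[\overline Z]=\int c(j^*T_{\overline X})\cap s(G\cap Z',Z').$$
The points outside $B$ contribute the sum in (\ref{goal}).

Take $m$ from Proposition \ref{loj}, and put $J=I_G+\mathrm{pr}_2^*I_B^m$. Every arc in $Z'$ centered over $B$ satisfies $\ord I_G\leq\ord I_{\overline S}\leq m\ord I_B$. So, near the preimage of $B$, the ideals $I_G$ and $J$ have the same integral closure on $Z'$, and hence the same Segre class. The remaining contribution is therefore
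\begin{equation}\label{excess}
\int c(j^*T_{\overline X})\cap s(V(J)\cap Z',Z').
\end{equation}
The ideal $J$ does not depend on $\nu$.

\medskip
\emph{Step 2: The excess contribution is $o(D)$.} Put $I=I_{\overline S}+I_B^m$, so that $\mathrm{pr}_2^*I\subset J$. Choose a very ample $L=L_1\boxtimes L_2$ such that $I\otimes L_2$ and $J\otimes L$ are globally generated. Put
$$\ell(J)=L^d\cdot Z'-(L-E_J)^d\cdot\mathrm{Bl}_JZ',$$
and define $\ell(\mathrm{pr}_2^*I)$ in the same way. Shrinking the ideal can only increase this number. Hence
$$\ell(J)\leq\ell(\mathrm{pr}_2^*I)=\binom dc\,(L_1^c)\,\bigl(L_2^n\cdot\overline Z-(L_2-E_I)^n\cdot\mathrm{Bl}_I\overline Z\bigr).$$
The divisor $E_I$ lies over the image of $\overline S\cap B$ in $X^*$, which has dimension less than $c$. By Lemma \ref{components} and Proposition \ref{null}, the right side is $o(D)$.

No component of $Z'$ lies in $G$, since $d>c$. Let $\beta_b$ be the pushforward of $E_J(L-E_J)^b\cdot\mathrm{Bl}_JZ'$, for $0\le b<d$. It is represented by an effective cycle on $G$, and $\sum_b\deg_L\beta_b=\ell(J)$. The Segre class in (\ref{excess}) is a fixed linear combination of the classes $L^a\cdot\beta_b$. On an effective cycle, the Chern numbers of a fixed bundle are bounded by a constant times the degree; this follows from \cite[Example 12.1.7]{Fulton} after a globally generated twist. So (\ref{excess}) is $o(D)$. This proves (\ref{goal}) and Theorem \ref{count}.

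\medskip
\emph{Step 3: Proof of Theorem \ref{main}.} We may enlarge $R$, pass to a finite \'etale cover of $S$ which carries a level structure, and then replace $S$ by a dense open part of its image in $X$. So $S$ is a subvariety of $X$ of dimension $s$. It is Hodge generic, because the generic Mumford--Tate group contains the connected algebraic monodromy group \cite[7.5]{Deligne}. Part (b) is now contained in Theorem \ref{count}.

For (a), let $c=c(\xi)<s$, where now $c=0$ is allowed. Choose an irreducible $S_1\subset S$ of dimension $c+1$ through a Hodge generic point. Every polygon $\xi'\neq\xi$ on or above $\xi$ has $c(\xi')\geq c+1$. By Proposition \ref{loj}, after shrinking $S_1$ and $\operatorname{Spec}R$, each set $S_{1,k}\cap W_{\xi'}$ is finite.

The set $S_{1,k}\cap W_\xi$ is nonempty after a further shrinking of $\operatorname{Spec}R$. This is clear if $c=0$. Otherwise it follows from Theorem \ref{count}, applied to a $c$-dimensional subvariety through a Hodge generic point of $S_1$. Since $X_k$ is smooth and $W_\xi$ has pure codimension $c$, this set has dimension at least one. All but finitely many of its points have Newton polygon exactly $\xi$. Finally, the supersingular polygon has $c=\sum_{i\le g}\lceil i/2\rceil=\lfloor(g+1)^2/4\rfloor$. \qed

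\medskip
\emph{Step 4: Proof of Corollary \ref{examples}.} A ring $R[1/r]$ maps to $\overline{\mathbb F}_p$ for all large $p$. The monodromy is Zariski dense for hyperelliptic curves \cite{ACampo}, hence for all curves, and also for plane quintics and cubic threefolds \cite{Beauville}. By Torelli's theorem, curves and hyperelliptic curves have $3g-3$ and $2g-1$ moduli. Plane quintics have genus $6$ and $12$ moduli. The supersingular codimensions for $g=5$ and $g=6$ are $9$ and $12$. This gives (ii) and (iii).

For (i), use the Albanese variety of the surface of lines of the cubic, which over $\C$ is the intermediate Jacobian. This family has $g=5$ and $10$ moduli \cite{CG}, and $c(\xi)\leq9$ for every $\xi$. Over a finite field, its first cohomology has the same Frobenius eigenvalues as $H^3(Y)(1)$ \cite{BSD}. \qed

\end{document}
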